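\documentclass[11pt,reqno]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\hd}{\mathsf{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\big\langle #1\big\rangle}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\dist}{dist}

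\begin{document}

\title[Hydrodynamic limit for reaction networks]{Hydrodynamic limit for mass-action\\ reaction networks of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive reaction-diffusion systems with mass-action kinetics from a lattice gas of random walkers that react on site, in the diffusive scaling with a bounded mean number of particles per site. The network is complex balanced. The order of the reactions, the number of species, the diffusivities and the dimension are arbitrary. For initial laws of bounded specific entropy, the empirical densities are tight and all their limits are global renormalised solutions. As long as a strong solution exists, the whole sequence converges to it, and local equilibrium propagates in relative entropy.

The main tool is the logarithmic truncation behind the adjusted relative entropy method for weak-strong uniqueness, which we iterate along a finite hierarchy of mesoscopic scales.
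\end{abstract}

\maketitle

\section{Introduction}

Reaction-diffusion systems are meant to describe many molecules that move at random and react when they meet. For $S$ species with diffusivities $a_i>0$ and mass-action kinetics, they take the form
\begin{equation}\label{rds}\tag{\textsc{rds}}
\partial_tu=A\Delta u+R(u),\qquad R(u)=\sum_r\kappa_r\,u^{\alpha_r}(\beta_r-\alpha_r),\qquad t>0,\ x\in\T^d.
\end{equation}
Here $A=\operatorname{diag}(a_1,\dots,a_S)$ and $\T^d=\mathbb R^d/\mathbb Z^d$. The index $r$ runs over finitely many reactions $\alpha_r\to\beta_r$ with $\alpha_r,\beta_r\in\mathbb N_0^S$ and rate constants $\kappa_r>0$.

For thermodynamically consistent networks, \eqref{rds} dissipates an entropy. The resulting bounds do not make $R(u)$ integrable, and the general global existence theory is therefore one of \emph{renormalised} solutions, due to Fischer~\cite{F15}. Such solutions coincide with a strong solution as long as the latter exists~\cite{F17}. Hopf~\cite{H22} extended this weak-strong uniqueness principle to strongly coupled systems by an argument resting on their entropy structure; see also~\cite{HT26}.

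In this paper we use the truncation technique of~\cite{F17,H22} for a different problem, the derivation of \eqref{rds} from a particle system. We show that the macroscopic limits of the standard lattice model are renormalised solutions, for all times and without any restriction on the order of the reactions.

\subsection{Stochastic modelling}
Let $\T_N=(\mathbb Z/N\mathbb Z)^d$. A configuration $\eta$ assigns to each $x\in\T_N$ the particle numbers $\eta(x)\in\mathbb N_0^S$. The Markov chain $(\eta_t)$ has two kinds of transitions:
\begin{itemize}
\item a particle of species $i$ hops from $x$ to a given neighbour, at rate $N^2a_i\eta_i(x)$;
\item $\eta(x)$ is replaced by $\eta(x)-\alpha_r+\beta_r$, at rate $\kappa_r(\eta(x))_{\alpha_r}$.
\end{itemize}
Here $(m)_\alpha=\prod_im_i(m_i-1)\cdots(m_i-\alpha_i+1)$. We write $w_\tau(\eta)$ for the rate of a transition $\tau$, $\eta^\tau$ for its result, and $\delta_\tau F=F(\eta^\tau)-F(\eta)$. The generator is $LF=\sum_\tau w_\tau\delta_\tau F$. In particular,
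\begin{equation}\label{Leta}
L\eta=A\Delta_N\eta+\mathsf R(\eta),\qquad \mathsf R(m)=\sum_r\kappa_r(m)_{\alpha_r}(\beta_r-\alpha_r),
\end{equation}
where $\Delta_NF(x)=N^2\sum_{x'\sim x}(F(x')-F(x))$. The mean of $\mathsf R$ under independent Poisson variables with mean vector $u$ is $R(u)$.

The network is \emph{complex balanced}~\cite{HJ} at $c\in(0,\infty)^S$ if
\begin{equation}\label{cb}
\sum_{r:\,\alpha_r=y}\kappa_rc^{\alpha_r}=\sum_{r:\,\beta_r=y}\kappa_rc^{\alpha_r}\qquad\text{for all }y\in\mathbb N_0^S.
\end{equation}
With $\Lambda(a,b)=a\log(a/b)-a+b\ge0$, this gives
\begin{equation}\label{Rdiss}
-\sum_iR_i(u)\log\frac{u_i}{c_i}=\sum_r\kappa_rc^{\alpha_r}\Lambda\big((u/c)^{\alpha_r},(u/c)^{\beta_r}\big)\ge0.
\end{equation}
If hops are read as first-order reactions, the whole lattice system is again a complex balanced network. The chain therefore does not explode~\cite{ACKK}, and the product $\nu$ of Poisson laws with means $c_i$ is invariant~\cite{ACK}. For a probability density $f$ with respect to $\nu$, the entropy dissipation and the Dirichlet form of the hops are
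\[
I(f)=\int\sum_\tau w_\tau\Lambda\big(f(\eta),f(\eta^\tau)\big)\dd\nu,\qquad
\cD(f)=N^{-2}\int\sum_{\tau\text{ hop}}w_\tau\big(\delta_\tau\sqrt f\big)^2\dd\nu\le N^{-2}I(f).
\]

\subsection{Motivation and strategy}
The derivation of reaction-diffusion equations from particle systems is a classical topic, see~\cite{DP,KL}. De Masi, Ferrari and Lebowitz~\cite{DFL} treated spin systems, in which occupation numbers are bounded. For independent walkers of one species, Boldrighini, De Masi, Pellegrinotti and Presutti~\cite{BDPP} allowed polynomial birth and death rates, provided deaths dominate at large occupation numbers. Mourragui~\cite{M} and, for two species, Perrut~\cite{P} applied Yau's relative entropy method~\cite{Y} under restrictions on the growth of the rates. Another line of work lets the number of particles per site diverge~\cite{AT,Ko}. To our knowledge, no hydrodynamic limit covering general reversible networks has been proved, and none leading to renormalised solutions.

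The obstruction is the same as for the differential equation. The entropy methods of~\cite{GPV,Y} control the moment $|\eta|\log|\eta|$, whereas the reaction rates grow like $|\eta|^q$, where $q$ is the order of the network. Higher moments are not available. Indeed, bounds making $\mathsf R(\eta)$ uniformly integrable would produce global weak solutions of \eqref{rds}, for which there is no general existence theorem.

In~\cite{F17,H22} this difficulty is removed by adjusting the relative entropy. In its linear part, $u$ is replaced by $\zeta(u)u$, where the cutoff $\zeta$ drops from $1$ to $0$ linearly in $\log|u|$ over an interval of length $K$. The reactions are then seen only on a bounded set. The new terms containing derivatives of $\zeta$ are at most $C/K$ times the entropy dissipation. This logarithmic gain was introduced in~\cite{F17}. In~\cite{H22} it is combined with coercivity bounds on the dissipation to estimate the diffusive terms without using their explicit form. We follow the same plan, with the dissipation of the particle system.

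\subsection{Technique}\label{technique}
The discussion in this subsection is informal. Suppose we truncate the average of $\eta$ over a ball of radius $\ell$. Since this average fluctuates, the chain rule produces an It\^o term of order $N^2\ell^{-2-d}$, which forces $\ell\gg N^{2/(d+2)}$. But a bounded average over such a ball still allows $\ell^d$ particles on one site. If $q$ is large, the reactions at that site are faster than the hops and cannot be controlled by the dissipation. So no single $\ell$ works.

We use instead finitely many scales $\ell_0\gg\ell_1\gg\dots\gg\ell_n$. Starting from the finest, we alternately average and truncate, with thresholds that increase towards the fine scales. The scale $\ell_n$ is so small a power of $N$ that reactions inside a ball of bounded density are slow.

The It\^o term at level $k$ is large, but it is present only where the average at scale $\ell_k$ is high. It matters only where the average at scale $\ell_{k-1}$ is moderate. By the entropy dissipation, both happen together on a volume fraction of order $\ell_{k-1}^2/N^2$. The total contribution is thus of order $\ell_{k-1}^2\ell_k^{-2-d}$, which tends to zero. Each level also contributes an error $C/K$, and the number of levels depends only on $d$ and $q$.

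This hierarchy is the new element of the proof. Block estimates go back to~\cite{GPV}, and regularity of coarse-grained densities has been used by Gess and Heydecker~\cite{GH} to handle superlinear zero-range rates. The final removal of the truncation follows~\cite{F15}.

\subsection{Outline}
Section~\ref{sec:results} contains the hypotheses, the two main theorems and examples. The hydrodynamic limit is proved in Section~\ref{sec:hydro}, and the convergence to strong solutions in Section~\ref{sec:strong}. Standard entropy and block estimates are collected in the appendix.

\subsection{Notations}
\begin{itemize}
\item For concentration vectors, $|u|=\sum_i|u_i|$. On $[0,\infty)^S$ we use the Hellinger metric, $\hd^2(u,u')=\sum_i(\sqrt{u_i}-\sqrt{u_i'})^2$. The function $\hd^2$ is jointly convex, and
\begin{equation}\label{hell}
\hd^2(u,u')\le|u-u'|,\qquad |u-u'|^2\le2(|u|+|u'|)\,\hd^2(u,u').
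\end{equation}
\item $B(x,\ell)$ is a closed Euclidean ball in $\T_N$, and $\|\cdot\|_1$ is the unnormalised $\ell^1(\T_N)$ norm.
\item Lattice functions are identified with functions on $\T^d$ that are constant on the cells $x/N+[0,1/N)^d$. In this way $\eta_t$ becomes the \emph{empirical density} $u^N(t)$.
\item $\mu_t=f_t\nu$ is the law of $\eta_t$, and $H(\cdot|\cdot)$ is the relative entropy.
\item $q=\max\{1,\max_r|\alpha_r|\}$ and $\cX(\eta)=N^{-d}\sum_x|\eta(x)|\log(1+|\eta(x)|)$.
\item For a fixed horizon $T$ and a function $X(x,\eta)$, we set $\av X=\E\int_0^TN^{-d}\sum_xX(x,\eta_t)\dd t$.
\end{itemize}

\section{Main results}\label{sec:results}

\subsection{Assumptions}
Let $d,S\ge1$ and $a_1,\dots,a_S>0$.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} Reactions: \eqref{cb} holds for some $c\in(0,\infty)^S$.
\item\label{A2} Entropy: $\sup_NN^{-d}H(\mu_0|\nu)<\infty$.
\item\label{A3} Initial profile: there is $u_0\in(L\log L(\T^d))^S$, with non-negative components, such that $\int\psi\,u^N(0)\dd x\to\int\psi\,u_0\dd x$ in probability for all $\psi\in C(\T^d)$.
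\end{enumerate}

\subsection{Definitions and results}

\begin{definition}[Renormalised solution \cite{F15}]\label{def:ren}
Let $u_i\ge0$ satisfy $u_i\in L^\infty(0,T;L^1(\T^d))$ and $\sqrt{u_i}\in L^2(0,T;H^1(\T^d))$ for all $i$ and all $T<\infty$. We call $u$ a renormalised solution of \eqref{rds} with datum $u_0$ if the quantity
\[
\cR(u)=\int\psi(0)\xi(u_0)\dd x+\iint\Big(\xi(u)\partial_t\psi-\sum_ia_i\nabla u_i\cdot\nabla\big(\psi D_i\xi(u)\big)+\psi D\xi(u)\cdot R(u)\Big)\dd x\dd t
\]
vanishes for all $\psi\in C_c^\infty([0,\infty)\times\T^d)$ and all $\xi\in C^\infty([0,\infty)^S)$ with compactly supported $D\xi$.
\end{definition}

\begin{theorem}[Hydrodynamic limit]\label{thm:hydro}
Assume \ref{A1}--\ref{A3}. The laws of the empirical densities $u^N$ are tight in $L^1_{\mathrm{loc}}([0,\infty);H^{-d}(\T^d)^S)$. Every limit point is concentrated on renormalised solutions of \eqref{rds} with datum $u_0$.
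\end{theorem}

By a \emph{strong solution} on $[0,T]$ we mean a smooth solution $\tilde u\colon[0,T]\times\T^d\to(0,\infty)^S$. We write $\nu_{\tilde u(t)}$ for the product of Poisson laws with means $\tilde u_i(t,x/N)$.

\begin{theorem}[Convergence to strong solutions]\label{thm:strong}
Assume \ref{A1}--\ref{A3}, and let $\tilde u$ be a strong solution on $[0,T]$ with $\tilde u(0)=u_0$. Then for every $t\in[0,T]$:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\E\big|\int\psi\,(u^N(t)-\tilde u(t))\dd x\big|\to0$ for all $\psi\in C(\T^d)$;
\item if $H(\mu_0|\nu_{\tilde u(0)})=o(N^d)$, then $H(\mu_t|\nu_{\tilde u(t)})=o(N^d)$.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not claim that the limit is unique beyond the lifespan of a strong solution, and we give no rate of convergence. Complex balance provides the invariant product measure. Networks without such a measure are not covered.
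\end{remark}

\subsection{Examples}
Every single reversible reaction
\[
\alpha_1\mathcal A_1+\dots+\alpha_S\mathcal A_S\rightleftharpoons\beta_1\mathcal A_1+\dots+\beta_S\mathcal A_S,\qquad\alpha\ne\beta,
\]
satisfies \ref{A1} for all rate constants. So does every detailed balanced network. Conservation of mass is not required. For $\mathcal A_1+\mathcal A_2\rightleftharpoons\mathcal A_3+\mathcal A_4$, smooth positive data give global strong solutions in every dimension~\cite{CGV,S}, so Theorem~\ref{thm:strong} holds for all times.

Since $H(\mu_0|\nu)\le\E[-\log\nu(\eta_0)]$, hypothesis \ref{A2} holds whenever $\E\,\cX(\eta_0)$ is bounded. Deterministic initial configurations are therefore admissible. So are products of Poisson laws whose means are the cell averages of any non-negative $u_0\in(L\log L)^S$.

\section{Hydrodynamic limit}\label{sec:hydro}

We fix $T<\infty$ and three parameters $K\ge2$, $M_0\ge2$ and $\ve\in(0,\frac1{100})$. Constants $C$ may depend on the model, on $T$ and on the bound in \ref{A2}, but not on $K,M_0,\ve,N$. Constants $C'$ may in addition depend on $K$ and $M_0$. The parameters stay fixed as $N\to\infty$, and $N$ is always assumed large in terms of them.

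\subsection{Truncation functions}

\subsubsection*{Scales}
Fix an integer $n$ with
\begin{equation}\label{n}
n+6>6\big((2d+12)q+d+1\big).
\end{equation}
Put $\theta=N^{1/(n+6)}$ and
\[
\ell_0=\lfloor\ve N\rfloor,\qquad \ell_k=\lfloor N\theta^{-k}\rfloor\quad(1\le k\le n+1),\qquad \ve_k=\ell_k/N,\qquad\sigma=\theta^{-5/2}.
\]
Then $10\le\ell_{k-1}/\ell_k\le2\theta$, $\ell_k\ge\theta^5/2$ and $\ell_n\le\theta^6$.

Let $\phi_k$ be the probability kernel on $\T_N$ proportional to $(1-|z|^2/\ell_k^2)_+^3$, and let $\pi_k$ be convolution with $\phi_k$. We have $\phi_k\le C\ell_k^{-d}$ and, for neighbours $z\sim z'$,
\begin{equation}\label{kernel}
|\phi_k(z')-\phi_k(z)|\le C\ell_k^{-1-d/3}\big(\phi_k(z)+\phi_k(z')\big)^{2/3}.
\end{equation}
Set $\Phi_k=\phi_k*\dots*\phi_{n+1}$ and $V^k=\Phi_k*\eta$. The kernel $\Phi_k$ is supported in $B(0,\frac32\ell_k)$ and bounded by $C\ell_k^{-d}$, and its increments between neighbours are at most $C\ell_k^{-d-1}$.

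For $k\ge1$, let $\bar\eta_k(x)$ be the average of $\eta$ over $B(x,8\ell_k)$, and let $b_k=|\bar\eta_k|$. There is $C_1=C_1(d)\ge1$ such that
\begin{equation}\label{C1}
2|V^k(y)|\le C_1b_k(x)\qquad\text{whenever }y\in B(x,6\ell_k).
\end{equation}

\subsubsection*{Truncations}
Define thresholds by $M_k'=e^KM_k$ and $M_{k+1}=64C_1M_k'$. Let $\vartheta\colon\mathbb R\to[0,1]$ be smooth, with $\vartheta=1$ on $(-\infty,0]$ and $\vartheta=0$ on $[1,\infty)$. Fix $\mathbf e\in[0,\infty)^S$ with $|\mathbf e|=1$, and put
\[
\zeta_k(u)=\vartheta\Big(\frac1K\log\frac{|u|}{M_k}\Big),\qquad\Theta_k(u)=\zeta_k(u)\,u+(1-\zeta_k(u))M_k\mathbf e .
\]
Then $D\Theta_k=\zeta_k\mathrm{Id}+(u-M_k\mathbf e)\otimes D\zeta_k$. Let $\Xi_k=D\Theta_kA-AD\Theta_k$, to which the term $\zeta_k\mathrm{Id}$ does not contribute. The following properties are immediate.
\begin{enumerate}[label=(t\arabic*)]
\item\label{t1} $\Theta_k(u)=u$ if $|u|\le M_k$, and $M_k\le|\Theta_k(u)|\le|u|$ otherwise. Moreover, $\Theta_k$ is constant on $\{|u|\ge M_k'\}$.
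\item\label{t2} $|D\Theta_k|\le C$, $|\Xi_k|\le C/K$ and $|D^2\Theta_k|+|D\Xi_k|\le C/(K|u|)$. Both $D^2\Theta_k$ and $\Xi_k$ vanish unless $M_k<|u|<M_k'$.
\end{enumerate}
For $u,u'\in[0,\infty)^S$, write $g=|u-u'|$ and $s=|u|+|u'|$. Then
\begin{equation}\label{taylor}
|\Theta_k(u')-\Theta_k(u)-D\Theta_k(u)(u'-u)|+|\Xi_k(u')-\Xi_k(u)|\,g\le\frac CK\frac{g^2}s+C\frac{g^3}{s^2}.
\end{equation}
Indeed, if $g\le s/4$, all points of the segment $[u,u']$ have norm at least $3s/8$, and \ref{t2} applies. If $g>s/4$, the left-hand side is at most $Cg\le16Cg^3/s^2$.

\subsubsection*{The hierarchy}
Set $W^{n+1}=V^{n+1}$ and, for $k=n,n-1,\dots,0$,
\[
U^k=\pi_kW^{k+1},\qquad W^k=\Theta_k(U^k),\qquad\cG_k=\{x:|U^k(x)|\le2M_k'\}.
\]
Thus $U^n=V^n$, and $|W^k|\le|U^k|\le|V^k|$ by \ref{t1}. We have $|\Theta_k(U^k)-U^k|\le2|V^k|\one_{\{|V^k|>M_k\}}$ and $U^k-V^k=\pi_k(W^{k+1}-V^{k+1})$. Downward induction and Jensen's inequality therefore give, for every configuration,
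\begin{equation}\label{crude}
\|W^k-V^k\|_{L^1(\T^d)}\le\frac{C\,\cX(\eta)}{\log M_k},\qquad0\le k\le n .
\end{equation}

\subsection{Coercivity properties of the entropy dissipation}

\begin{lemma}[Two-point estimate]\label{l:two}
Let $1\le k\le n+1$. Let each of $Y,Y'$ be one of the fields $V^k,\bar\eta_k$, and let $|h|\le5\ell_{k-1}$. Then
\[
\av{\big(\hd^2(Y,Y'(\cdot+h))-\sigma\big)_+}\le C\ve_{k-1}^2 .
\]
\end{lemma}

\begin{proof}
Write $\ell=\ell_k$, and suppose first that $|h|\le\ell$. Then $Y(x)$ and $Y'(x+h)$ are averages of $\eta$, with weights at most $C\ell^{-d}$, inside one cube $Q=Q(x)$ of side $20\ell$. In the notation of Lemma~\ref{l:lsi}, they have the same conditional mean $\bar\eta_Q$ under $\nu$.

Let $P$ be a component of either average, multiplied by $\ell^d/C$ so that the weights are at most one. Put $X=\frac14\big((\sqrt P-\sqrt{\bar P})^2-\log^2N\big)_+$. By \eqref{bern},
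\[
\nu[e^X|\cF_Q]\le1+2e^{-(\log N)^2/2}\le1+N^{-2}.
\]
The entropy inequality and \eqref{lsi} give $\int Xf_t\dd\nu\le C\ell^2\cD_Q(f_t)+N^{-2}$. We average over $x$, using $\sum_x\cD_{Q(x)}\le C\ell^d\cD$, and integrate in time using \eqref{dir}. With the triangle inequality through $\bar\eta_Q$, this yields
\[
\av{\big(\hd^2(Y,Y'(\cdot+h))-C\ell^{-d}\log^2N\big)_+}\le C\ve_k^2 .
\]

A general $h$ is a sum of $m\le C\ell_{k-1}/\ell_k$ steps of length at most $\ell$. The squared distance is at most $m$ times the sum of the squared distances of the steps. It remains to note that $m^2\ve_k^2\le C\ve_{k-1}^2$ and $Cm^2\ell^{-d}\log^2N\le C\theta^{-3}\log^2N\le\sigma$.
\end{proof}

By \eqref{hell} and Lemma~\ref{l:ent}, it follows that for $|h|\le5\ell_{k-1}$
\begin{equation}\label{L1}
\av{|V^k(\cdot+h)-V^k|}+\av{|V^{k-1}-V^k|}\le C(\sigma+\ve_{k-1}^2)^{1/2}.
\end{equation}

We next consider the places where the density is high at level $k$ although it is moderate at level $k-1$. Define
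\begin{align*}
\cN_k&=\{x:\dist(x,\cG_{k-1})\le4\ell_{k-1}\}&&(1\le k\le n+1),\\
\cB_k&=\{x\in\cN_k:b_k(x)\ge M_k/C_1\}&&(1\le k\le n).
\end{align*}
Note that $b_k\ge64$ on $\cB_k$.

\begin{lemma}[Mass of the concentration sets]\label{l:bad}
For $1\le k\le n$,
\begin{align}
\av{|U^k-V^k|\one_{\cG_k}}&\le C\ve_k^2,\label{bad1}\\
\av{b_k\one_{\cB_k}}&\le C\ve_{k-1}^2,\label{bad2}\\
\av{|W^k-V^k|\one_{\cN_k}}&\le C\ve_{k-1}^2.\label{bad3}
\end{align}
\end{lemma}

\begin{proof}
Estimate \eqref{bad3} holds trivially for $k=n+1$. Assume it for $k+1$. Then \eqref{bad1} follows from $U^k-V^k=\pi_k(W^{k+1}-V^{k+1})$.

Let $x\in\cB_k$, and choose $x_0\in\cG_{k-1}\cap B(x,4\ell_{k-1})$. Since $\pi_{k-1}|W^k|(x_0)\le2M_{k-1}'$, Markov's inequality provides at least $\ell_{k-1}^d/C$ sites $y\in B(x,5\ell_{k-1})$ with $|W^k(y)|\le4M_{k-1}'$. At such a site, \ref{t1} gives $U^k(y)=W^k(y)$. Hence $y\in\cG_k$ and $|U^k(y)|\le b_k(x)/16$. Consequently,
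\[
\tfrac9{16}b_k(x)\le\hd^2\big(\bar\eta_k(x),U^k(y)\big)\le2\hd^2\big(\bar\eta_k(x),V^k(y)\big)+2|U^k-V^k|(y).
\]
Since $b_k(x)\ge64$ and $\sigma\le1$, summation over these sites gives
\[
b_k(x)\one_{\cB_k}(x)\le\frac C{\ell_{k-1}^d}\sum_{y\in B(x,5\ell_{k-1})}\Big[\big(\hd^2(\bar\eta_k(x),V^k(y))-\sigma\big)_++\big(|U^k-V^k|\one_{\cG_k}\big)(y)\Big].
\]
Lemma~\ref{l:two} and \eqref{bad1} now imply \eqref{bad2}.

Finally, let $x\in\cN_k$. If $|U^k(x)|\le M_k$, then $x\in\cG_k$ and $W^k(x)=U^k(x)$. Otherwise \eqref{C1} shows that $x\in\cB_k$ and $|W^k-V^k|(x)\le C_1b_k(x)$. This proves \eqref{bad3} for $k$.
\end{proof}

\begin{lemma}[Gradient bounds]\label{l:grad}
For $0\le k\le n$ there is a field $Z_k\ge0$ with $\av{Z_k}\le C\ve_k^2$ and the following properties. If $\dist(x,\cG_k)\le1$, then
\begin{equation}\label{osc}
\Big(\sum_y\phi_k(x-y)|W^{k+1}(y)-U^k(x)|\Big)^2\le C|U^k(x)|\,(\sigma+Z_k(x)).
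\end{equation}
If moreover $k\ge1$ and $x'\sim x$, then $g=|U^k(x')-U^k(x)|$ and $s=|U^k(x)|+|U^k(x')|$ satisfy
\begin{equation}\label{grad}
g^2\le C\ell_k^{-2}s\,(\sigma+Z_k(x)),\qquad g^3\le C\ell_k^{-3}s^2b_k(x).
\end{equation}
\end{lemma}

\begin{proof}
Write $\ell=\ell_k$, $W=W^{k+1}$, $V=V^{k+1}$ and $B=B(x,2\ell)$. Note that $B\subset\cN_{k+1}$. By \eqref{hell},
\[
O(x):=\ell^{-2d}\sum_{y,y'\in B}\hd^2(W(y),W(y'))\le C(\sigma+Z_k(x)),
\]
where
\[
Z_k(x)=\ell^{-2d}\sum_{y,y'\in B}\Big[\big(\hd^2(V(y),V(y'))-\sigma\big)_++\big(|W-V|\one_{\cN_{k+1}}\big)(y)\Big].
\]
Lemma~\ref{l:two} and \eqref{bad3} give $\av{Z_k}\le C\ve_k^2$.

Let $p\le C\ell^{-d}$ be a probability kernel on $B$, and let $\bar U=\sum_yp(y)W(y)$. By \eqref{hell}, the Cauchy--Schwarz inequality and the convexity of $\hd^2$,
\begin{equation}\label{cs}
\Big(\sum_y\ell^{-d/2}p(y)^{1/2}|W(y)-\bar U|\Big)^2\le C|\bar U|\,\ell^{-d}\sum_{y\in B}\hd^2(W(y),\bar U)\le C|\bar U|\,O(x).
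\end{equation}
The choice $p=\phi_k(x-\cdot)$ gives \eqref{osc}.

Now take $p=\frac12(\phi_k(x-\cdot)+\phi_k(x'-\cdot))$, so that $|\bar U|=s/2$. The difference of the two kernels has sum zero. By \eqref{kernel}, it is bounded by $C\ell^{-1-d/3}p^{2/3}\le C\ell^{-1-d/2}p^{1/2}$. Thus \eqref{cs} gives the first bound in \eqref{grad}. For the second, H\"older's inequality and $|W|\le|V|$ yield
\[
g\le C\ell^{-1}\sum_{y\in B}(p|W|)^{2/3}(\ell^{-d}|W|)^{1/3}\le C\ell^{-1}s^{2/3}b_k(x)^{1/3}.\qedhere
\]
\end{proof}

\subsection{Evolution of the truncated densities}
Define
\[
\cE^k=LU^k-A\Delta_NU^k-R(U^k),\qquad\Gamma^k(x)=\sum_\tau w_\tau|\delta_\tau U^k(x)|^2 .
\]
The quadratic variation $\Gamma^k$ will be needed only on the sets $\cT_0=\cG_0$ and
\[
\cT_k=\{x\in\cG_k:|U^k(x)|\ge M_k-1,\ \dist(x,\cG_{k-1})\le\ell_{k-1}\},\qquad1\le k\le n.
\]

\begin{lemma}[Quadratic variation]\label{l:qv}
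For $0\le k\le n$ we have $|\delta_\tau U^k|\le1$ and $\av{\Gamma^k\one_{\cT_k}}\to0$.
\end{lemma}

\begin{proof}
Let $\tau$ be a reaction at a site $z$ or a hop from $z$, and let $j\le n$. Then $\delta_\tau U^j$ is supported in $B(z,2\ell_j)$, and
\begin{equation}\label{prop}
\|\delta_\tau U^j\|_1+\ell_j^d\max|\delta_\tau U^j|\le C\|\delta_\tau W^{j+1}\|_1,\qquad|\delta_\tau W^j|\le C|\delta_\tau U^j|.
\end{equation}
In particular, $|\delta_\tau U^j|\le C\ell_j^{-d}\le1$. Hence $\delta_\tau W^j$ vanishes outside $\cG_j$.

\emph{Reactions.} These observations give
\[
\sum_{x\in\cG_k}|\delta_\tau U^k(x)|^2\le C\ell_k^{-d}\sum_{x\in\cG_n}\Phi_n(x-z).
\]
The reactions therefore contribute at most $C\ell_k^{-d}\av{\one_{\cG_n}\Phi_n*(1+|\eta|)^q}$. By Lemma~\ref{l:one}, this is $O(\ell_k^{-d})$.

\emph{Hops.} Consider a hop that changes $U^k$ at some point of $\cT_k$. Call a level $j\in\{1,\dots,n\}$ \emph{engaged} if $|U^j|\ge M_j-1$ somewhere in $B(z,2\ell_j)$. If $k\ge1$, level $k$ is engaged. Let $j\ge k$ be the largest engaged level, with $j=0$ if there is none. At all levels $j'>j$ we have $\delta_\tau W^{j'}=\delta_\tau U^{j'}$. Thus $\delta_\tau U^j=\delta_\tau V^j$, which is at most $C\ell_j^{-d-1}$. By \eqref{prop},
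\[
\sum_x|\delta_\tau U^k(x)|^2\le C\ell_k^{-d}\ell_j^{-2}.
\]
The hops with $j=0$ contribute at most $CN^2\ell_0^{-d-2}\av{|\eta|}$, which tends to zero.

If $j\ge1$, we claim that $B(z,\ell_j)\subset\cB_j$. The lower bound on $b_j$ follows from \eqref{C1}. For the inclusion in $\cN_j$, it suffices to show $\dist(z,\cG_{j-1})\le2\ell_{j-1}$. If $j=k$, this follows from the definition of $\cT_k$. If $j>k$, the hop must change $U^{j-1}$ at a point of $\cG_{j-1}$, since otherwise it would not affect $U^k$ on $\cG_k$. This proves the claim.

The number of particles at sites $z$ with $B(z,\ell_j)\subset\cB_j$ is at most $C\sum_{x\in\cB_j}b_j(x)$. By \eqref{bad2}, their hops contribute at most
\[
CN^2\ell_k^{-d}\ell_j^{-2}\ve_{j-1}^2\le C\theta^2\ell_k^{-d}\le C\theta^{-3}.\qedhere
\]
\end{proof}

\begin{proposition}[Approximate equation]\label{p:main}
We have $\limsup_{N\to\infty}\av{|\cE^0|\one_{\cG_0}}\le C/K+C'\ve$.
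\end{proposition}

\begin{proof}
By \eqref{Leta}, $\cE^n=\Phi_n*\mathsf R(\eta)-R(V^n)$. Lemma~\ref{l:one} thus gives $\av{|\cE^n|\one_{\cG_n}}\to0$. Since $\ve_k\to0$ for $k\ge1$, it suffices to prove that for $1\le k\le n$
\begin{equation}\label{rec}
\av{|\cE^{k-1}|\one_{\cG_{k-1}}}\le C\av{|\cE^k|\one_{\cG_k}}+\frac CK+C'\ve_{k-1}+o(1).
\end{equation}
Write $U,\Theta,\Xi,\pi,\phi$ for $U^k,\Theta_k,\Xi_k,\pi_{k-1},\phi_{k-1}$. Define the two chain rule remainders
\[
\mathcal J=L\Theta(U)-D\Theta(U)LU,\qquad\mathcal P=\Delta_N\Theta(U)-D\Theta(U)\Delta_NU .
\]
Since $U^{k-1}=\pi\Theta(U)$, we have the identity
\begin{align*}
\cE^{k-1}={}&\pi\big[D\Theta(U)\cE^k\big]+\pi\mathcal J+\big(\pi[D\Theta(U)R(U)]-R(U^{k-1})\big)\\
&+\pi\big[\Xi(U)\Delta_NU-A\mathcal P\big].
\end{align*}
We estimate the four terms on $\cG_{k-1}$. The first gives the first term in \eqref{rec}, because $D\Theta(U)=0$ outside $\cG_k$.

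\emph{It\^o term.} By \ref{t2} and $|\delta_\tau U|\le1$, we have $|\mathcal J|\le C\Gamma^k\one_{\{M_k-1\le|U|\le M_k'+1\}}$. Hence
\[
\av{|\pi\mathcal J|\one_{\cG_{k-1}}}\le C\av{\Gamma^k\one_{\cT_k}}\to0 .
\]

\emph{Reaction term.} For $x\in\cG_{k-1}$ and any $y$,
\[
|D\Theta(U(y))R(U(y))-R(U^{k-1}(x))|\le C'|W^k(y)-U^{k-1}(x)| .
\]
If $|U(y)|\le M_k$, this is the local Lipschitz continuity of $R$. Otherwise the left-hand side is bounded by $C'$, while $|W^k(y)-U^{k-1}(x)|\ge M_k-2M_{k-1}'\ge1$. By \eqref{osc}, the reaction term contributes at most $C'(\sigma+\ve_{k-1}^2)^{1/2}$.

\emph{Gradient terms.} Summation by parts shows that $\pi[\Xi(U)\Delta_NU](x)$ equals
\[
-\frac{N^2}2\sum_y\sum_{y'\sim y}\big[\phi(x-y')\Xi(U(y'))-\phi(x-y)\Xi(U(y))\big]\big(U(y')-U(y)\big).
\]
Let $g=|U(y')-U(y)|$ and $s=|U(y)|+|U(y')|$. We use \eqref{taylor}, the bound $|\Xi|\le C/K$, and $\sum_x|\phi(x-y')-\phi(x-y)|\le C/\ell_{k-1}$. This gives
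\begin{equation}\label{edges}
\sum_{x\in\cG_{k-1}}\big|\pi[\Xi(U)\Delta_NU-A\mathcal P](x)\big|\le CN^2\sum_{(y,y')}\Big(\frac1K\frac{g^2}s+\frac{g^3}{s^2}+\frac1K\frac g{\ell_{k-1}}\Big).
\end{equation}
By \ref{t1} and \ref{t2}, the sum may be restricted to neighbours with $y\in\cN_k$ and
\[
\max\{|U(y)|,|U(y')|\}>M_k,\qquad\min\{|U(y)|,|U(y')|\}<M_k'.
\]
For such a pair, \eqref{C1} gives $y\in\cB_k$ and $s\le C_1b_k(y)$. Moreover $\dist(y,\cG_k)\le1$, so \eqref{grad} applies. Finally, $g/\ell_{k-1}\le g^2/s+s/\ell_{k-1}^2$. The contribution of \eqref{edges} is therefore at most
\[
\frac{CN^2}K\Big(\frac{\av{Z_k}}{\ell_k^2}+\frac{\av{b_k\one_{\cB_k}}}{\ell_{k-1}^2}\Big)+\frac{CN^2}{\ell_k^2}\Big(\sigma+\frac1{\ell_k}\Big)\av{b_k\one_{\cB_k}}\le\frac CK+C\theta^2\Big(\sigma+\frac1{\ell_k}\Big),
\]
by Lemma~\ref{l:grad} and \eqref{bad2}. The last term is $O(\theta^{-1/2})$, and \eqref{rec} follows.
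\end{proof}

Let $\rho_\ve$ be the probability density on $\T^d$ proportional to $(1-|x|^2/\ve^2)_+^3$. Let $\psi$ be smooth, and let $\xi$ be smooth and constant on $\{|u|\ge M_0'\}$. For non-negative $u\in L^1((0,T)\times\T^d)^S$, put $u_\ve=\rho_\ve*\Theta_1(u)$ and
\[
\cR_{\ve,t}(u)=\int\psi(0)\xi(\rho_\ve*u_0)\dd x+\int_0^t\!\!\int\Big(\xi(u_\ve)\partial_t\psi+\psi D\xi(u_\ve)\cdot\big(A\Delta u_\ve+R(u_\ve)\big)\Big).
\]
This functional is bounded and continuous on $L^1$.

\begin{corollary}\label{cor}
For every $t\le T$,
\[
\limsup_{N\to\infty}\E\Big|\int\psi(t)\xi(U^0_t)\dd x-\cR_{\ve,t}(V^1)\Big|\le\Big(\frac CK+C'\ve\Big)\|\psi\|_\infty\|D\xi\|_\infty .
\]
\end{corollary}

\begin{proof}
Apply Dynkin's formula to $\int\psi\,\xi(U^0)\dd x$. The remainder $L\xi(U^0)-D\xi(U^0)\cdot LU^0$ and the rate of quadratic variation of $\xi(U^0(x))$ are both bounded by a multiple of $\Gamma^0\one_{\cG_0}$. By Lemma~\ref{l:qv}, the remainder and the martingale vanish in the limit. By Proposition~\ref{p:main}, we may replace $LU^0$ by $A\Delta_NU^0+R(U^0)$, with the stated error.

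Outside $\cG_1$ we have $|V^1|\ge|U^1|\ge M_1'$, so $\Theta_1(U^1)=\Theta_1(V^1)$ there. Hence $\av{|W^1-\Theta_1(V^1)|}\to0$ by \eqref{bad1}. The kernels $N^d\phi_0$ and $N^d\Delta_N\phi_0$ converge uniformly to $\rho_\ve$ and $\Delta\rho_\ve$, and $W^1$ is bounded. In the time integral we may therefore replace $U^0$ and $\Delta_NU^0$ by $(V^1)_\ve$ and $\Delta(V^1)_\ve$.

At time zero, \eqref{crude} and Lemma~\ref{l:ent} give $\E\|U^0_0-V^0_0\|_{L^1}\le C/\log M_1\le C/K$. By \ref{A3}, $V^0_0(x)\to\rho_\ve*u_0(x)$ in probability for every $x\in\T^d$. Since $\xi$ is bounded, the claim follows.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem~\ref{thm:hydro}]
The field $V^1$ does not depend on $K,M_0,\ve$, and $\E\int_0^T\|V^1_t-u^N(t)\|_{H^{-d}}\dd t\to0$. As $T$ is arbitrary, it suffices to prove tightness of $V^1$ in $L^1((0,T)\times\T^d)^S$ and to identify its limits.

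\emph{Tightness.} We know that $\av{|V^1|}\le C$. By \eqref{L1}, spatial translations of macroscopic length at most $\ve$ change $V^1$ by at most $C\ve+o(1)$ in expected $L^1$ norm.

For translations in time, note that $|\Delta_NU^0|\le C'\ve^{-2}$ and
\[
|LW^0|\le C\one_{\cG_0}\big(|\cE^0|+|\Delta_NU^0|+|R(U^0)|+\Gamma^0\big).
\]
Dynkin's formula, Proposition~\ref{p:main} and Lemma~\ref{l:qv} give, uniformly in $h\in(0,T)$,
\[
\E\int_0^{T-h}\|W^0_{t+h}-W^0_t\|_{L^1}\dd t\le C'\ve^{-2}h+o(1).
\]
By \eqref{crude} and \eqref{L1}, $\av{|W^0-V^1|}\le C/\log M_0+C\ve+o(1)$. We choose $M_0$ large, then $\ve$ small, then $h$ small. This shows that all small translations change $V^1$ by an arbitrarily small amount in expected $L^1$ norm, as $N\to\infty$. Tightness follows from the Kolmogorov--Riesz criterion.

\emph{Regularity.} Let $V^1\to u$ in law along a subsequence. Lemma~\ref{l:two} with $k=1$ and $\ve=|h|$ gives
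\[
\E\int_0^T\!\!\int\hd^2\big(u(t,x+h),u(t,x)\big)\dd x\dd t\le C|h|^2
\]
for all small $h$. By Fatou's lemma, $\sqrt{u_i}\in L^2(0,T;H^1)$ almost surely. The norm of $L^\infty(0,T;L^1)$ is lower semicontinuous on $L^1$, so it is almost surely finite at $u$ by \eqref{max}.

\emph{The equation.} Fix $\xi,\psi$ as in Definition~\ref{def:ren}, with $\psi$ vanishing near $t=T$ and afterwards. Choose $M_0$ such that $\xi$ is constant on $\{|u|\ge M_0\}$. Corollary~\ref{cor} with $t=T$ yields
\[
\E|\cR_{\ve,T}(u)|\le(C/K+C'\ve)\|\psi\|_\infty\|D\xi\|_\infty .
\]
Almost surely, $\Theta_1(u)$ is bounded and lies in $L^2(0,T;H^1)$, being a Lipschitz function of $(\sqrt{u_i})_i$. Hence $u_\ve\to\Theta_1(u)$ in $L^2(0,T;H^1)$ as $\ve\to0$. After an integration by parts, we obtain $\cR_{\ve,T}(u)\to\cR(\Theta_1(u))$.

By \ref{t1}, either $\Theta_1(u)=u$, or both values lie in the set where $\xi$ is constant. Thus $\cR(\Theta_1(u))=\cR(u)$, which does not depend on $K$. Fatou's lemma gives $\E|\cR(u)|\le CK^{-1}\|\psi\|_\infty\|D\xi\|_\infty$ for every $K$, so $\cR(u)=0$ almost surely. A countable dense family of pairs $(\xi,\psi)$ completes the proof.
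\end{proof}

\section{Convergence to strong solutions}\label{sec:strong}

We use the following case of the main theorem of~\cite{F17}.

\begin{theorem}[Fischer]\label{thm:fischer}
Let $\Omega$ be a bounded Lipschitz domain, and let $A_1,\dots,A_S$ be smooth, uniformly elliptic matrix fields on $\overline\Omega$. Let $R$ be locally Lipschitz, with $R_i(u)\ge0$ when $u_i=0$, and with $\sum_iR_i(u)\log(u_i/c_i)\le0$. Suppose that $\partial_tu_i=\nabla\cdot(A_i\nabla u_i)+R_i(u)$, with no-flux boundary conditions, has a solution that is smooth and strictly positive on $[0,T]\times\overline\Omega$. Then every renormalised solution with the same initial datum coincides with it on $(0,T)$.
\end{theorem}

This result applies to the torus as well. Take $\Omega=\{z\in\mathbb R^2:1<|z|<2\}^d$, put $x_j=\arg z_j/(2\pi)$, and let $A_i$ be block diagonal with blocks $a_i(2\pi|z_j|)^2\mathrm{Id}_2$. For a function $u=u(x)$ we have $A_i\nabla u\cdot\nabla\Psi=a_i\nabla_xu\cdot\nabla_x\Psi$. Integrating over the radii shows that renormalised and strong solutions on $\T^d$ lift to such solutions on $\Omega$.

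\begin{proof}[Proof of Theorem~\ref{thm:strong}]
By \eqref{Rdiss}, Theorem~\ref{thm:fischer} and the proof of Theorem~\ref{thm:hydro}, $V^1\to\tilde u$ in $L^1((0,T)\times\T^d)$ in probability. By \eqref{L1}, the same holds for $V^n$.

(i) By density we may take $\psi=\psi(x)$ smooth. Let $M_0>\max|\tilde u|$, and let $\xi$ be the $i$-th component of $\Theta_0$. Then $\cR_{\ve,t}(V^1)\to\cR_{\ve,t}(\tilde u)$ in mean as $N\to\infty$. Moreover, $\cR_{\ve,t}(\tilde u)\to\int\psi\,\tilde u_i(t)\dd x$ as $\ve\to0$. By \eqref{crude} and Lemma~\ref{l:ent},
\[
\E\Big|\int\psi\,\big(\xi(U^0_t)-u^N_i(t)\big)\dd x\Big|\le C\|\psi\|_{C^1}\Big(\frac1{\log M_0}+\ve\Big).
\]
We combine this with Corollary~\ref{cor}, and let $\ve\to0$, then $K\to\infty$, then $M_0\to\infty$.

(ii) Let $\mathcal H(u)=\int\sum_i\Lambda(u_i,c_i)\dd x$. The logarithm of $\mathrm d\nu_{\tilde u(t)}/\mathrm d\nu$ is affine in $\eta$. Hence (i) implies
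\[
N^{-d}H(\mu_t|\nu_{\tilde u(t)})=N^{-d}H(\mu_t|\nu)-\mathcal H(\tilde u(t))+o(1).
\]
In view of \eqref{ed}, it suffices to show
\begin{equation}\label{liminf}
\liminf_{N\to\infty}N^{-d}\int_0^tI(f_s)\dd s\ge\mathcal H(\tilde u(0))-\mathcal H(\tilde u(t)).
\end{equation}
Put $z=\tilde u/c$. By \eqref{Rdiss}, the right-hand side equals
\[
\int_0^t\!\!\int\Big(\sum_ia_i\frac{|\nabla\tilde u_i|^2}{\tilde u_i}+\sum_r\kappa_rc^{\alpha_r}\Lambda(z^{\alpha_r},z^{\beta_r})\Big)\dd x\dd s .
\]
We use two elementary facts. First, $\Lambda(a,b)\ge\lambda a-(e^\lambda-1)b$ for all $\lambda\in\mathbb R$. Second, $\nu(\eta)(\eta(x))_\alpha=c^\alpha\nu(\eta')$, where $\eta'$ is $\eta$ with the particles $\alpha$ removed at $x$.

For a hop of species $i$ from $x$ to $x'$, choose $\lambda=\log(\tilde u_i(x/N)/\tilde u_i(x'/N))$. The hops then contribute to $I(f_s)$ at least
\[
-\sum_ia_i\sum_x\E[\eta_{s,i}(x)]\Big(\Delta_N\log\tilde u_i+\frac{\Delta_N\tilde u_i}{\tilde u_i}\Big)(s,x/N).
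\]
After division by $N^d$, this converges boundedly to $\sum_ia_i\int|\nabla\tilde u_i|^2/\tilde u_i\dd x$, by (i).

For a reaction $\alpha\to\beta$ at $x$ with rate constant $\kappa$, fix $m\in\mathbb N$. Choose $\lambda=\log z^{\alpha-\beta}(s,x/N)$, and discard the configurations with $|\eta(x)|-|\alpha|>m$. With $g_\alpha(j)=(j)_\alpha\one_{\{|j|-|\alpha|\le m\}}$, this reaction contributes at least
\[
\kappa\,\E\big[\lambda\,g_\alpha(\eta_s(x))-(e^\lambda-1)c^{\alpha-\beta}g_\beta(\eta_s(x))\big].
\]
The function $g_\alpha$ is bounded. Its Poisson mean is $u^\alpha p_m(u)$, where $p_m(u)$ is the probability that a Poisson variable of mean $|u|$ is at most $m$. By Lemma~\ref{l:one} and the convergence $V^n\to\tilde u$, the space-time average of the last expression tends to
\[
\kappa c^\alpha\int_0^t\!\!\int p_m(\tilde u)\,\Lambda(z^\alpha,z^\beta)\dd x\dd s .
\]
Letting $m\to\infty$ proves \eqref{liminf}.
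\end{proof}

\section{Appendix}

\subsection{Auxiliary estimates}
The following facts are standard in substance, cf.~\cite{KL}. We include proofs because the rates are unbounded.

\begin{lemma}[Entropy bounds]\label{l:ent}
Assume \ref{A1} and \ref{A2}. Then
\begin{gather}
H(\mu_t|\nu)+\int_0^tI(f_s)\dd s\le H(\mu_0|\nu),\label{ed}\\
\int_0^T\cD(f_t)\dd t\le CN^{d-2},\qquad\sup_t\E\,\cX(\eta_t)\le C,\label{dir}\\
\mathbb P\Big(\sup_{t\le T}\cX(\eta_t)>\lambda\Big)\le C/\lambda\qquad\text{for all }\lambda>0.\label{max}
\end{gather}
\end{lemma}

\begin{proof}
The total rate $w=\sum_\tau w_\tau$ satisfies $\|w\|_{L^2(\nu)}\le CN^{d+2}$. If $f_0$ is bounded above and away from zero, then so is $f_t$. All sums in the forward equation then converge absolutely, and \eqref{ed} holds with equality. The general case follows by truncating $f_0$ and applying Fatou's lemma.

The first bound in \eqref{dir} is a consequence of \eqref{ed}. The second follows from the entropy inequality, since $\int e^{N^d\cX/2}\dd\nu\le e^{CN^d}$.

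For the stationary chain, the expected number of jumps landing in $\{\cX>\lambda\}$ before time $T$ is $T\int_{\{\cX>\lambda\}}w\dd\nu$. By the Cauchy--Schwarz inequality, the event in \eqref{max} therefore has stationary probability at most $e^{-\lambda N^d/8}$ for $\lambda\ge C$. The law of our chain has relative entropy $H(\mu_0|\nu)$ with respect to the stationary one. The entropy inequality for events now gives \eqref{max}.
\end{proof}

Let $Q\subset\T_N$ be a cube of side $\ell<N$. Let $\cF_Q$ be generated by the configuration outside $Q$ and the number of particles of each species in $Q$. We denote by $\bar\eta_Q$ the average of $\eta$ over $Q$, and by $\cD_Q$ the part of $\cD$ due to hops inside $Q$.

\begin{lemma}[Local equilibrium]\label{l:lsi}
For every density $f$, with $f_Q=\nu[f|\cF_Q]$,
\begin{equation}\label{lsi}
H(f\nu|f_Q\nu)\le C\ell^2\cD_Q(f).
\end{equation}
If $p\colon Q\to[0,1]$, $P=\sum_yp(y)\eta_i(y)$ and $\bar P=\nu[P|\cF_Q]$, then
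\begin{equation}\label{bern}
\nu\big((\sqrt P-\sqrt{\bar P})^2>s\,\big|\,\cF_Q\big)\le2e^{-s/2}\qquad\text{for all }s>0.
\end{equation}
\end{lemma}

\begin{proof}
Given $\cF_Q$, the particles in $Q$ are independent and uniformly distributed under $\nu$. The simple random walk on a segment of length $\ell$ satisfies a logarithmic Sobolev inequality with constant $C\ell^2$, and this inequality tensorises~\cite{DS}. Taking the product over all coordinates of all particles gives \eqref{lsi}.

Conditionally, $P$ is a sum of independent variables with values in $[0,1]$. The Chernoff bounds $e^{-y^2/(2\bar P+y)}$ for $\{P\ge\bar P+y\}$ and $e^{-y^2/(2\bar P)}$ for $\{P\le\bar P-y\}$ imply \eqref{bern}.
\end{proof}

\begin{lemma}[One-block estimate]\label{l:one}
Let $g\colon\mathbb N_0^S\to\mathbb R$ be bounded by a multiple of $(1+|\cdot|)^q$. Let $\hat g(u)$ be its mean under independent Poisson variables with mean vector $u$. For fixed $M\ge1$, put
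\[
X(x)=\one_{\{|V^n(x)|\le M\}}\big|\Phi_n*g(\eta)(x)-\hat g(V^n(x))\big| .
\]
Then $\av X\to0$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Constants may depend on $g$ and $M$ here. Write $\ell=\ell_n$. On its support, $\Phi_n=\phi_n*\phi_{n+1}$ is at least $\ell^{-2d-12}/C$. Hence $X\le C\ell^{(2d+12)q}$.

Let $Q$ be the cube of side $4\ell+1$ centred at $x$. Pinsker's inequality and \eqref{lsi} give
\[
\int X(x)f_t\dd\nu\le\sup\nu[X(x)|\cF_Q]+C\ell^{(2d+12)q+1}\cD_Q(f_t)^{1/2}.
\]
By \eqref{dir}, the space-time average of the last term is at most $C\ell^{(2d+12)q+1+d/2}/N$. This tends to zero by \eqref{n}.

It remains to bound the conditional mean. If $|\bar\eta_Q|>2M$, the event $|V^n(x)|\le M$ has conditional probability at most $Ce^{-\ell^d/C}$ by \eqref{bern}. Suppose that $|\bar\eta_Q|\le2M$. The occupation numbers at two distinct sites are then multinomial, with uniformly bounded moments of every order. They are asymptotically independent Poisson variables with mean $\bar\eta_Q$, uniformly in $\bar\eta_Q$. Since $\Phi_n\le C\ell^{-d}$, both $\Phi_n*g(\eta)(x)-\hat g(\bar\eta_Q)$ and $V^n(x)-\bar\eta_Q$ tend to zero uniformly in conditional mean square. The continuity of $\hat g$ completes the proof.
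\end{proof}

\end{document}
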